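\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}

\title[Epimorphisms of Floer-thin knots and volume]{Epimorphisms between groups of Floer-thin knots do not increase the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the group of a knot $K$ maps onto the group of a knot $J$. By comparing the $L^2$-Alexander invariants at $t=1$, we prove that $\vol(K)\geq\vol(J)$ when the top knot Floer homology of each knot lies in a single $\Z/2$-grading. This includes all quasi-alternating knots. No assumption is made on the degree of the epimorphism.
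\end{abstract}

\maketitle

\section{Introduction}

In the 1970s, Simon asked in what sense a knot $K$ must be more complicated than a knot $J$ when there is an epimorphism $G_K\to G_J$ between their groups. Agol and Liu \cite{AL} proved that only finitely many $G_J$ occur for a given $K$. S\'anchez-Peralta \cite{SP}, building on work of Friedl and L\"uck \cite{FL}, proved that the genus cannot increase.

The same question is asked for $\vol(K)$, the total volume of the hyperbolic pieces of the exterior (see \cite{SW} for background). The inequality $\vol(K)\geq\vol(J)$ follows from the properties of the Gromov norm when the epimorphism comes from a proper map of nonzero degree. But many epimorphisms kill the longitude, and that argument then says nothing. Agol and Liu bound $\vol(J)$ by the presentation length of $G_K$, which $\vol(K)$ does not control. For a different relation, ribbon concordance, Agol and Ren \cite{AR} proved the volume inequality between fibered knots.

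In 2006, Li and Zhang \cite{LZ} defined the $L^2$-Alexander invariant $\Delta^{(2)}_K(t)$, a determinant of the Fox matrix of $G_K$. A theorem of L\"uck and Schick gives $\Delta^{(2)}_K(1)=\exp(\vol(K)/6\pi)$, and Ben Aribi \cite{BA} used this to show that the invariant detects the unknot. The formula does not involve the fundamental class, so it remains useful in degree zero.

Let $K$ have genus $g$, and let $a_g$ be the coefficient of $t^g$ in its symmetrized Alexander polynomial. We call $K$ \emph{pure} if $\dim\HFK(K,g;\Q)=|a_g|$, that is, if this group lies in one $\Z/2$-grading.

\begin{thm}[Main theorem]\label{main}
Let $G_K\to G_J$ be an epimorphism of knot groups, with $K$ pure. Assume that $J$ is pure, or that the commutator subgroup of $G_J$ is residually torsion-free nilpotent. Then
$$\vol(K)\geq\vol(J).$$
\end{thm}

Every knot with thin knot Floer homology is pure. Purity is also preserved by Murasugi sums of minimal genus Seifert surfaces \cite{Ni}. Quasi-alternating knots are thin \cite{MO}, so we obtain the following.

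\begin{cor}
An epimorphism between the groups of two quasi-alternating knots does not increase the volume.
\end{cor}

We do not settle the question for arbitrary knots. The obstruction is described in Section \ref{open}.

Fuglede--Kadison determinants can increase or decrease under a quotient of the group. Our starting point is a case where they cannot increase.

\begin{thm}\label{erase}
Let $F$ be free on $x_1,\dots,x_r$, let $w_1,\dots,w_k\in F*\langle u\rangle$, and let $A=(\partial w_i/\partial x_j)$. Let $\bar A$ be obtained by setting $u=1$. Then for all $T>0$,
$${\det}_{\mathcal N(F*\langle u\rangle)}(I+T^2AA^*)\geq{\det}_{\mathcal N(F)}(I+T^2\bar A\bar A^*).$$
\end{thm}

To deduce Theorem \ref{main}, we cut the exterior of $K$ along a sutured hierarchy. Purity ensures that every piece is a rational homology product. Long segments of cyclic covers reduce the problem to a free target. We then rebuild the source from the target, one free generator at a time, and apply Theorem \ref{erase} at each step. The use of towers of cyclic covers to simplify equations and sutured pieces is in the spirit of Howie \cite{How} and Agol \cite{Ag}. Theorem \ref{erase} is related to Lyons' inequalities for tree entropy \cite{Ly}.

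Section \ref{prelim} sets up the determinants and the sutured pieces. Section \ref{secerase} proves Theorem \ref{erase}, Section \ref{secfree} treats free targets, and Section \ref{secmain} proves Theorem \ref{main}. Two technical propositions are proved in Section \ref{sectech}, and Section \ref{open} lists some questions.

\section{Preliminaries}\label{prelim}

We write $G^{(n)}$ for the rational derived series: $G^{(0)}=G$, and $G^{(n+1)}$ is the kernel of $G^{(n)}\to H_1(G^{(n)};\Q)$. We set $G^{(\omega)}=\bigcap_nG^{(n)}$.

Knot groups are residually finite, locally indicable, and virtually of the form $F\rtimes\Z$ with $F$ free. By Scott's core theorem, each finitely generated subgroup is the group of a finite aspherical $2$-complex. See \cite{AFW} for these facts.

\subsection{Determinants with marked columns}

Matrices act on row vectors. For a matrix $A$ over a group von Neumann algebra $\mathcal N(G)$, set
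$$L(A)=\tfrac12\tr\log(AA^*)\in[-\infty,\infty).$$
We use the following standard properties \cite[Chapters 3 and 13]{Luc}.
\begin{itemize}
\item $L$ is unchanged by induction to a larger group, and is multiplied by the index under restriction to a subgroup of finite index.
\item $L(BA)=L(B)+L(A)$ for square $B$. If the rows of $A$ are split into $A'$ and $A''$, then $L(A)\leq L(A')+L(A'')$.
\item (\emph{Integrality.}) If $G$ is residually finite and $B$ is an injective square matrix over $\Z G$, then $L(B)\geq0$. Hence $L(B)=0$ if $B$ is invertible over $\Z G$.
\end{itemize}

Let $S$ be a set of columns, called \emph{marked}, and let $U$ be the set of the other columns. Define
$$Z(A,S)=\inf_{T\geq1}\big(L(A_S\,|\,TA_U)-|U|\log T\big).$$

\begin{lem}\label{Z}
\begin{enumerate}
\item $Z(A,S)$ is nondecreasing in $S$, and is at most $L(A)$.
\item If $\Pi$ is the projection onto $\{v:vA_U=0\}$, then
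$$Z(A,S)=L(A_U^*)+\tfrac12\tr\log\big(\Pi A_SA_S^*\Pi\big)\big|_{\operatorname{im}\Pi}.$$
\item $Z(BA,S)=L(B)+Z(A,S)$ for square $B$. Appending rows $A'$ supported on $S$ increases $Z$ by at most $L(A')$.
\item $Z$ is unchanged if we append a row together with an unmarked column whose only nonzero entry is a group element in that row.
\end{enumerate}
\end{lem}

\begin{proof}
For $C=A_SA_S^*+\eta$ with $\eta>0$, we have
$$T^{-2|U|}\det(C+T^2A_UA_U^*)=\det C\cdot\det(T^{-2}+A_U^*C^{-1}A_U).$$
This is nonincreasing in $T$. The same identity for a subset of $U$ gives (1). As $T\to\infty$, polar decomposition and the Schur complement formula identify the limit with $\det(A_U^*A_U)\det(\Pi C\Pi)$. Letting $\eta\downarrow0$ gives (2). Part (3) follows from the definition. By (2), adding multiples of an unmarked column to other columns preserves $Z$, which gives (4).
\end{proof}

Let $X$ be a finite $2$-complex and $S$ a set of edges. We set $Z(X,S)=Z(\partial_2,S)$, where $\partial_2$ is the Fox matrix over $\Z\pi_1X$. If $X$ is disconnected, we sum over its components. By (4), $Z$ is unchanged by a \emph{Tietze move}, which adds an unmarked edge and a cell equating it to an existing path.

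\begin{lem}\label{usc}
Let $X_n$ be a subcomplex of a $d_n$-sheeted cover of $X$, containing all but $o(d_n)$ of its cells. Let $S_n$ consist of the lifts of $S$ in $X_n$ and $o(d_n)$ other edges. Then $\limsup Z(X_n,S_n)/d_n\leq Z(X,S)$.
\end{lem}

\begin{proof}
Fix $T$ and $\eta>0$. The operators $\eta+A_SA_S^*+T^2A_UA_U^*$ of the complexes $X_n$ are uniformly bounded. For each $r$, away from $o(d_n)$ cells, a loop of length at most $r$ is null-homotopic in $X_n$ exactly when its image is null-homotopic in $X$. So the normalized traces of polynomials in these operators converge to those for $X$. The same then holds for the logarithm. Now take the infimum over $T$ and $\eta$.
\end{proof}

\begin{thm}[L\"uck--Schick; see {\cite[Chapter 4]{Luc}} and \cite{LZ}]\label{LS}
Let $X$ be a finite aspherical presentation complex of $G_K$, and let $\mu$ be an edge which is nontrivial in $G_K$. Then $Z(X,\{\mu\})=\log\Delta^{(2)}_K(1)=\vol(K)/6\pi$.
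\end{thm}

\subsection{The determinant of an image}

Let $X$ be connected, and let $\rho$ be a homomorphism from $\pi_1X$ to a knot group, with image $H$. A \emph{cycle} is a closed edge path killed by $\rho$. It defines a row over $\Z H$, indexed by the edges.

Since $H$ is locally indicable, $\Z H$ embeds in its Linnell skew field $\D(H)$, and rank over $\D(H)$ is von Neumann rank. If $\theta\colon H\to\Z$ is onto, then $\D(H)$ is the Ore field of fractions of a skew Laurent ring $\D(\ker\theta)[t^{\pm1}]$. See \cite{JL}.

Choose a finite aspherical $2$-complex $X^\sharp\supset X^1$ with the same vertices as $X$, such that $\pi_1X^\sharp=H$ and the inclusion induces $\rho$. Set
$$h(X,S)=Z(X^\sharp,S).$$
The $2$-cells of $X^\sharp$ form a $\Z H$-basis of its module of cycles. They are independent over $\D(H)$, because $b_2^{(2)}(H)=0$ \cite[Theorem 4.1]{Luc}.

After Tietze moves, two choices of $X^\sharp$ give two bases of the same module. So $h$ is well defined, by integrality. It is nondecreasing in $S$, and is unchanged by adding unmarked edges that do not enlarge $H$. It is multiplied by the index when we pass to the cover defined by a finite index subgroup of $H$.

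\begin{lem}\label{h}
\begin{enumerate}
\item If the rows of $A$ are cycles which form a basis of the $\D(H)$-span of all cycles, then $h(X,S)\leq Z(A,S)$.
\item Suppose that $H$ is free, and that $E$ is a connected subgraph containing all vertices, with $\rho(\pi_1E)=H$. Let $\cC$ be a finite family of cycles of $X$ whose $\D(H)$-span contains the cycles of $E$. Then $h(X,E)$ is at most the total length $\|\cC\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After Tietze moves, $A=B\partial_2$, where $\partial_2$ belongs to $X^\sharp$ and $B$ is an injective square matrix over $\Z H$. Apply integrality.

(2) The kernel of $\pi_1E\to H$ is normally generated by part of a free basis. So the cycles of $E$ have a basis $A_0$, and $h(X,E)=L(A_0)$.

Let $(A_E|A_U)$ be the matrix of $\cC$. Expressing the edges outside $E$ by paths in $E$ gives $A_E+A_UW=BA_0$, with $B$ and $W$ over $\Z H$. By hypothesis, some matrix over $\D(H)$ sends $(B|A_U)$ to $(I|0)$. Hence $(B|A_U')$ has independent columns, where $A_U'$ is a maximal independent set of columns of $A_U$. Discard rows so that $(B|A'_U)$ becomes square and injective.

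The projection $\Pi$ associated with $A_U'$ kills $A_U$. By Lemma \ref{Z}(2) and (3),
$$Z\big((A_E|A_U'),E\big)=Z\big((BA_0|A_U'),E\big)=L(B|A_U')+L(A_0)\geq L(A_0).$$
The left side is at most the sum of the logarithms of the lengths of the remaining cycles.
\end{proof}

\subsection{Pure sutured manifolds}

We use the terminology of \cite{J1,J2}, and take sutured Floer homology over $\Q$. For a balanced sutured manifold $Q$, the Euler characteristic of $\SFH(Q)$ is $\pm|H_1(Q,R_-;\Z)|$, or zero if this group is infinite \cite{FJR}.

We call a connected taut balanced $Q$ \emph{pure} if $\dim\SFH(Q)=|H_1(Q,R_-;\Z)|$. This number is its \emph{weight} $d(Q)$. By \cite[Theorem 1.5]{J1}, a knot is pure exactly when the complement of a minimal genus Seifert surface is pure.

A pure $Q$ satisfies $H_*(Q,R_\pm;\Q)=0$. It follows that $R_\pm$ and $\partial Q$ are connected and that $H_2(Q)=0$. In particular $Q$ is strongly balanced. The next proposition collects results of Juh\'asz.

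\begin{prop}\label{juh}
Let $Q$ be pure.
\begin{enumerate}
\item $d(Q)=1$ if and only if $Q$ is a product.
\item Cutting $Q$ along finitely many incompressible product annuli gives reduced pure pieces of weight at most $d(Q)$.
\item If $Q$ is reduced and is not a product, one of the following holds.
\begin{enumerate}
\item A horizontal surface cuts $Q$ into two pure pieces of smaller weight.
\item Every nonzero class in $H^1(Q;\Z)$ is dual to a surface $\Sigma$ which decomposes $Q$ into pure pieces of smaller weight. Moreover $\Sigma$ has no closed component, and each circle of $\partial\Sigma$ meets both $R_+$ and $R_-$.
\end{enumerate}
\end{enumerate}
All these pieces are $\pi_1$-injective in $Q$.
\end{prop}

\begin{proof}
Part (1) is the detection of products \cite{J1,J2}. Recall also that taut manifolds have $\SFH\neq0$ \cite[Theorem 1.4]{J1}, and that $\SFH$ is multiplicative under disjoint union.

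A reduced manifold is reached by cutting along incompressible product annuli \cite[\S2]{J2}. When $H_2=0$, neither these cuts nor horizontal cuts increase $\dim\SFH$; see \cite[\S8]{J1} and \cite[\S5]{J2}. Both kinds of cut preserve the total order of $H_1(\,\cdot\,,R_-)$, by excision and the exact sequence of a triple. Since this order is at most $\dim\SFH$, each piece is pure and the weights multiply to $d(Q)$. This gives (2). By (1), it also gives (a) unless $Q$ is horizontally prime.

If $Q$ is reduced and horizontally prime, the support of $\SFH(Q)$ spans a polytope of dimension $b_1(Q)$. Every nonzero class is dual to a nice surface giving a taut $Q'$, and $\SFH(Q')$ is the summand on the corresponding face \cite[\S\S4 and 6]{J2}. This summand is proper, because the opposite face also has nonzero homology. The condition on $\partial\Sigma$ is arranged by \cite[Lemma 4.5]{J1}.

The isomorphism of \cite[Theorem 1.3]{J1} matches the generators for $Q'$ with the outer generators of a diagram for $Q$, preserving local intersection signs. So $\SFH(Q')$ and the summand have the same Euler characteristic up to sign. The summand lies in one parity, hence every component of $Q'$ is pure.

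All the cutting surfaces are incompressible, since the results are taut. This gives the last assertion.
\end{proof}

\subsection{Systems of blocks}

A \emph{model} of $Q$ is a finite $2$-dimensional CW pair $(P,R)\simeq(Q,R_-)$, where $R$ is a graph containing all vertices. Models exist because $Q$ is built on $R_-$ with handles of index one and two. They are aspherical.

\begin{defn}
A \emph{block} of a $2$-complex $X$ is a $\pi_1$-injective map $P\to X$, where $(P,R)$ is one of the following:
\begin{itemize}
\item a model of a reduced pure non-product $Q$; the block then has \emph{weight} $d(Q)\geq2$;
\item a single disc, with $R$ its boundary minus one open edge; the block is then \emph{elementary}, of weight $1$.
\end{itemize}
The map sends edges of $R$ to edge paths. It identifies the cells of $P\smallsetminus R$ with distinct cells of $X$, which the block \emph{owns}.

A \emph{system} is a finite $2$-complex with a family of blocks, such that each $2$-cell has exactly one owner and each edge has at most one. Edges without an owner are \emph{sources}.
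\end{defn}

The \emph{dependency graph} has the blocks and the sources as nodes. There is an arrow $a\to B$ for each occurrence of $a$, or of an edge owned by $a$, in the paths attaching the graph $R$ of $B$. The system is \emph{acyclic} if this graph has no directed cycle.

Given $\rho\colon\pi_1X\to G$, a block is \emph{silent} if $\rho$ kills $\pi_1P$. Silent blocks lift to the $G$-cover. So a directed cycle of silent blocks has a \emph{holonomy} in $G$, defined up to conjugacy.

Call $G$ \emph{ordered} if it has a left order in which every nontrivial finitely generated subgroup $H$ has a nondecreasing epimorphism $\theta_H\colon H\to\Z$. Suppose that $G$ is countable and has a descending sequence of normal subgroups with trivial intersection and torsion-free abelian factors. Ordering each factor lexicographically in a rational basis then makes $G$ ordered. For $G$ free of finite rank we use the lower central series, so that the order is also invariant under conjugation.

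\begin{prop}\label{res}
Let $Q$ be pure, $R$ a graph homotopy equivalent to $R_-$, and $\rho$ a homomorphism from $\pi_1Q$ to an ordered group. Then $Q$ has a model $(P,R)$ which is a system, with the edges of $R$ as sources, such that:
\begin{enumerate}
\item all blocks are silent, and the holonomy of each directed cycle has a positive conjugate;
\item all weights are at most $d(Q)$, and they are smaller if $Q$ is a reduced non-product and $\rho$ is nontrivial.
\end{enumerate}
\end{prop}

\begin{prop}\label{tail}
If $J$ is pure, then $G_J^{(n)}$ is locally free for some $n$.
\end{prop}

Both propositions are proved in Section \ref{sectech}.

We can now \emph{refine} a non-silent block $(P,R)$ of an acyclic system. Replace its $2$-cells by the model of Proposition \ref{res}. Keep each edge that it owned, and equate that edge to a path in the new model by an elementary block. The new blocks are silent and have smaller weight. Every directed cycle lies inside one refined block.

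Refinement keeps the old edges, the vertices and the sources, and does not change $\pi_1X$. It does not change $Z(X,S)$ either, the new edges being unmarked. Indeed, after Tietze moves, the old and new cells are two bases of one $\Z\pi_1P$-module. The group $\pi_1P$ is residually finite and injects in $\pi_1X$, so integrality applies.

\section{Erasing a free generator}\label{secerase}

We prove Theorem \ref{erase} in a form adapted to covers. Let $Y$ be a finite connected graph, $U$ a finite set of extra loops at its vertices, and $p_1,\dots,p_k$ edge paths in $Y\cup U$.

For $O\subset U$, erase the loops of $U\smallsetminus O$ from the paths. Let $A_O$ be the matrix over $\Z\pi_1(Y\cup O)$ whose rows are the resulting chains, keeping only the columns of edges of $Y$. Fix $T>0$, and set
$$C_O=I+T^2A_OA_O^*,\qquad f(O)=\tr\log C_O.$$

\begin{prop}\label{erase2}
We have $f(U)\geq f(\emptyset)$.
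\end{prop}

\begin{lem}\label{TU}
Let $A(z)$ be a finite matrix over $\Z[z^{\pm1}]$, such that the rows of $A(1)$ are chains of paths in a tree. Then, for the Haar probability measure on the circle,
$$\int_{|z|=1}\log\det\big(I+T^2A(z)A(z)^*\big)\geq\log\det\big(I+T^2A(1)A(1)^*\big).$$
\end{lem}

\begin{proof}
By Cauchy--Binet, the determinant is $\sum_mT^{2\operatorname{size}(m)}|m(z)|^2$, summed over the square minors $m$, including the empty one. The matrix $A(1)$ is a transposed network matrix, so every $m(1)$ is $0$ or $\pm1$ \cite[\S19.3]{Sch}. Discard the terms with $m(1)=0$. The other minors are nonzero integer Laurent polynomials, so $\int\log|m(z)|\geq0$. The weighted inequality of arithmetic and geometric means gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{erase2}]
Choose $\ell$ bounding the lengths of the paths, the total number of traversals of any edge or loop, and the valences. All our operators then have spectrum in $[1,b]$, where $b=1+T^2\ell^2$.

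A finite cover of $Y\cup O$ extends to $Y\cup U$, with the other loops lifting to loops. We take all lifts of the paths. This preserves $\ell$, and multiplies $f(O)$ and $f(U)$ by the degree.

Suppose that two such operators differ by an operator of von Neumann rank at most $\kappa$. Their spectral distribution functions then differ by at most $\kappa$, so
\begin{equation}\label{rank}
|\tr g(C)-\tr g(C')|\leq\kappa\int_1^b|g'|.
\end{equation}
For $O'\subset U\smallsetminus O$, this applies to $C_{O\cup O'}$ and the operator induced from $C_O$, with $\kappa=2\ell|O'|$.

Fix $\eta>0$ and a polynomial $p$ with $\int_1^b|(p-\log)'|\leq\eta$. Let $r=2\ell(1+\deg p)$. Given $O$, pass to a finite cover of $Y\cup O$ of girth greater than $4r$. Choose $O'\subset U\smallsetminus O$ whose loops are more than $4r$ apart, with $|O'|\geq c|U\smallsetminus O|$. Here $c>0$ depends only on $\ell$ and $r$.

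For $u\in O'$, consider the paths contained in the $r$-ball about $u$, which is a tree with loops attached. Let $A_u(z)$ be their matrix, with $u$ replaced by $z$ and the other loops erased. Put $C_u(z)=I+T^2A_u(z)A_u(z)^*$.

The trace of $p(C_{O\cup O'})$ is a sum over closed chains of at most $\deg p$ overlapping paths. Each chain meets at most one $u\in O'$, and contributes exactly when its exponent sum in $u$ is zero. Therefore
$$\tr p(C_{O\cup O'})-\tr p(C_O)=\sum_{u\in O'}\int_{|z|=1}\big(\tr p(C_u(z))-\tr p(C_u(1))\big).$$
Deleting columns preserves total unimodularity, so Lemma \ref{TU} applies to each $A_u$. Using \eqref{rank} on both sides, we get
$$f(O\cup O')\geq f(O)-4\ell\eta|O'|.$$

Iterate from $O=\emptyset$, dividing by the degree of the current cover. The total loss is at most $4\ell\eta$ times the original number of loops. The normalized size of $U\smallsetminus O$ tends to zero, and hence so does the normalized difference $f(U)-f(O)$, by \eqref{rank}. Finally let $\eta\to0$.
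\end{proof}

\section{Systems over a free group}\label{secfree}

\begin{prop}\label{free}
Let $X$ be a connected acyclic system with set of sources $E$, and let $S\supset E$. Suppose that $\rho$ has free image and that all blocks are silent. Then
$$Z(X,S)\geq h(X,S)-h(X,E)-3|E|.$$
\end{prop}

We first show that directed cycles can be removed cheaply in covers.

\begin{lem}\label{feedback}
Label the arrows of a finite directed graph by elements of a finitely generated free group $\Phi$, so that all directed cycles have positive holonomy. For each $\varepsilon>0$ there is a finite index subgroup $\Phi_0$ with the following property. For every finite index normal subgroup $\Phi'\subset\Phi_0$ of $\Phi$, some set of at most $\varepsilon[\Phi:\Phi']$ nodes of the $\Phi/\Phi'$-cover meets all its directed cycles.
\end{lem}

\begin{proof}
We use induction on the number of arrows, and may assume that the graph is strongly connected and has an arrow. Let $H\neq1$ be its holonomy group. The class $\theta_H$ is nonnegative on directed cycles. So it is represented by nonnegative integers on the arrows, with maximum $w>0$.

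By M.~Hall's theorem, for any $m$ we can choose $\Phi_0$ with $\theta_H(\Phi_0\cap H)\subset m\Z$. These integers then define levels modulo $m$ on the cover. Delete the nodes in $w$ consecutive levels, chosen so that their proportion is at most $w/m$. Every remaining directed cycle uses only arrows carrying $0$. Take $m$ large, and apply the induction hypothesis to this smaller graph.
\end{proof}

\subsection{The quantity to be preserved}

Let $\mathcal A$ be a finite family of edge paths in a finite connected graph $Y$. For each path, add a marked edge and a cell equating the two. Let $V(\mathcal A)$ be the value of $Z$ on the resulting complex, the edges of $Y$ being unmarked.

Then $V$ is nondecreasing in $\mathcal A$ and multiplicative under finite covers. Suppose that the paths of $\mathcal B$ are products of those of $\mathcal A$ and their inverses, and let $A'$ be the matrix of these relations. Integrality and Lemma \ref{Z}(3) give
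\begin{equation}\label{sub}
V(\mathcal A\cup\mathcal B)\leq V(\mathcal A)+L(A').
\end{equation}

To prove Proposition \ref{free}, realize $\rho$ by a cellular map to a connected graph $Y$, which has the same vertices as $X$ and has the image of $\rho$ as its group. We will modify $X$, $E$, $S$, $Y$ and $\rho$, and we allow $X$ to become disconnected. We also carry a family $M$ of paths generating the fundamental groupoid of $Y$. Set
$$\Psi=V(M\cup\rho(S))-V(M\cup\rho(E)).$$

Initially let $M=\rho(E)$. This family generates. Indeed, an edge owned by a silent block has the same image as a path in the graph $R$ of that block, and the system is acyclic. By \eqref{sub},
\begin{equation}\label{start}
\Psi\geq h(X,S)-h(X,E)-|E|.
\end{equation}
Each source will be \emph{closed} or \emph{open}. At the start they are all closed.

\subsection{Opening a source}

The \emph{cone} of a source $e$ is the set of nodes reached by directed paths from $e$. We say that $e$ is \emph{ready} if it is closed and the following hold:
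\begin{itemize}
\item every block of its cone is silent;
\item two directed paths from $e$ with the same end still have the same end when they are lifted, from a fixed lift $\tilde e$, to the $\pi_1Y$-cover of $X$.
\end{itemize}
Each node of the cone then has a preferred lift. Among the lifts of nodes of the cone, a preferred block depends only on preferred ones.

Give $\tilde e$ the value $1$. Extend this, block by block in the order of dependency, to a rational cocycle supported on the edges of the preferred lifts. This is possible because $H^2(P,R;\Q)=0$ for every block. Multiply by an integer $N\geq1$ to obtain integer values $n_a$.

Attach a new loop $u$ to $Y$ at the origin of $\rho(e)$, and add $u$ to $M$. For each edge $a$ of the cone, replace $\rho(a)$ by
$$g_a\,u^{n_a}\,g_a^{-1}\,\rho(a).$$
Here $g_a$ is the projection of the path, in the universal cover of $Y$, from the origin of the preferred lift of $a$ to the origin of $\tilde e$. The boundary of a cell of the cone now maps to a conjugate of $u^{\sum\pm n_a}=1$. The other cells are unaffected. So we have a new map $\rho$, which gives back the old one when $u$ is erased. We declare $e$ open.

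The first term of $\Psi$ does not decrease. Indeed, by a Tietze move we may regard $u$ itself as a marked edge. Deleting its column can only lower the determinant, and Proposition \ref{erase2} then applies for each $T$.

Among the sources, only $e$ has changed its image, to $u^N\rho(e)$. By \eqref{sub}, the second term of $\Psi$ grows by at most
$$\frac12\int_{|z|=1}\log\Big(2+\frac{|1-z^N|^2}{|1-z|^2}\Big)\leq\frac12\log12<2,$$
where we used $\int\log|1-z|=0$. Thus \emph{opening a source lowers $\Psi$ by at most $2$}.

By the normal form in free products, the graph of open sources remains $\pi_1$-injective in $Y$ on each component.

\subsection{Rounds}

Opening sources can make blocks non-silent. A \emph{round} consists of three steps.
\begin{enumerate}
\item Open ready sources, one after another, until none is ready.
\item Refine all non-silent blocks with respect to $\rho$.
\item Pull everything back to a finite regular cover of $Y$. Using Lemma \ref{feedback}, delete the $2$-cells of a small set of lifts of the new blocks, so that the system becomes acyclic. The edges owned by these blocks become closed sources, and are added to $S$.
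\end{enumerate}
In step (3), we also require the cover to separate the ends of every pair of paths which still prevents a closed source with silent cone from being ready. There are finitely many such pairs. After a round, the system is acyclic and all its blocks are silent.

\begin{lem}\label{term}
After finitely many rounds there is no closed source.
\end{lem}

\begin{proof}
Finite multisets in a well-ordered set are well-ordered. In this order, replacing an element by finitely many smaller ones is a strict decrease \cite{DM}.

To a directed path, associate the multiset of the weights of its blocks. Let $\mathfrak m(e)$ be the multiset of these multisets, over all directed paths from $e$. Let $n(e)$ be the number of pairs of such paths with the same end. Order the pairs $(\mathfrak m,n)$ lexicographically. We show that their maximum over the closed sources decreases in each round.

Step (1) does not change the dependency graph. Suppose that $e$ is still closed after it, and let $e'$ be a lift of $e$ at the end of the round. Each directed path from $e'$ projects to an old path from $e$. An old path avoiding the refined blocks has at most one preimage, with the same weights. An old path meeting a refined block has only preimages with strictly smaller multisets.

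So $\mathfrak m(e')<\mathfrak m(e)$ if the cone of $e$ contained a non-silent block. Otherwise $\mathfrak m(e')\leq\mathfrak m(e)$, and $n(e')<n(e)$ by the choice of cover.

A new source $e''$ comes from a refined block $B$. This block lies in the cone of a source $e$ opened during the round. Each path from $e''$ has a smaller multiset than some old path from $e$ through $B$. Hence $\mathfrak m(e'')<\mathfrak m(e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
Fix $\varepsilon>0$ and a real number $z>Z(X,S)$. Normalize all quantities by the total degree of the covers taken so far.

In each round, the proportion of deleted blocks can be made as small as we like. By Lemma \ref{usc}, we can therefore keep the normalized $Z$ below $z$. The images of the new sources are products of paths of $M$, of a length which is bounded before the cover is chosen. So by \eqref{sub}, in round $k$ we can make both the normalized number of new sources and the normalized loss in $\Psi$ from step (3) smaller than $2^{-k}\varepsilon$.

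By Lemma \ref{term}, we reach an acyclic system $X'$ with silent blocks and only open sources $E'$. By \eqref{start}, its normalized $\Psi$ is at least
$$h(X,S)-h(X,E)-3|E|-3\varepsilon.$$

We claim that all blocks of $X'$ are elementary. Otherwise, take a non-elementary block $(P,R)$ all of whose predecessors are elementary blocks or sources. Then $R\to X'$ can be homotoped into the graph $E'$. This graph is $\pi_1$-injective in $Y$ and the block is silent, so $\pi_1R$ dies in $X'$. But $\pi_1R\to\pi_1P\to\pi_1X'$ is injective. Also $\pi_1R\neq1$, since a taut manifold with $R_-$ a disc is a product. This is a contradiction.

So $X'$ collapses onto $E'$, and $Z(X',S')=L(A')$, where $A'$ expresses the edges of $S'\smallsetminus E'$ as paths in $E'$. Since $E'$ is $\pi_1$-injective, $L(A')$ can be computed over $\pi_1Y$. Then \eqref{sub} gives $\Psi\leq Z(X',S')$. Let $\varepsilon\to0$ and $z\to Z(X,S)$.
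\end{proof}

\section{Comparison of the volumes}\label{secmain}

\subsection{Segments of cyclic covers}

A \emph{state} consists of:
\begin{itemize}
\item a connected system $X$ with sources $E$, and a set of edges $S\supset E$;
\item a homomorphism $\rho\colon\pi_1X\to G_J$, with image $H$;
\item a finite family $\cC$ of cycles, whose $\D(H)$-span contains every $\D(H)$-combination of cycles which is supported on $E$.
\end{itemize}
Refinement turns a state into a state, without changing $|S|$, $\|\cC\|$, $Z$ or $h$. If the blocks are silent, the cover defined by a finite index subgroup of $H$ is also a state, and these four numbers are multiplied by the index.

\begin{prop}\label{seg}
Consider a state and an epimorphism $\theta\colon H\to\Z$. Suppose that all blocks are silent for $\theta\rho$, and that $\theta$ is positive on directed cycles. Then for large $m$ there are acyclic states $X_m$, with image in $\ker\theta$ and with blocks lifted from $X$, such that
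\begin{align*}
|S_m|&\leq m|S|+O(1),&\|\cC_m\|&\leq m\|\cC\|+O(1),\\
\limsup Z(X_m,S_m)/m&\leq Z(X,S),&h(X_m,S_m)&\geq m\,h(X,S)-O(1).
\end{align*}
\end{prop}

\begin{proof}
Let $X_\infty$ be the infinite cyclic cover, with deck transformation $t$. Directed cycles are positive, so we can assign integer levels to the lifted nodes in such a way that $t$ adds $1$ and no arrow lowers the level. Owned cells receive the level of their block. Below, $c$ is a large constant independent of $m$.

Take the union of the sources and of the images of the blocks with levels in $[0,m]$. Since $X_\infty$ is connected and periodic, one component $X_m$ of this union contains all edges with levels in $[c,m-c]$. It is an acyclic system. Its sources are lifts of $E$, together with boundedly many edges of negative level. Also $X_m\cup tX_m\subset X_{m+1}$.

Let $S_m$ consist of the lifts of $S$ and of all edges of $X_m$ with levels outside $[2c,m-2c]$. This gives the bound on $|S_m|$. The complex $X_m$ embeds in a cyclic cover $\hat X$ of degree $m+O(1)$, missing $O(1)$ cells. Lemma \ref{usc} gives the bound on $Z$.

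\smallskip
\emph{The bound on $h$.} Fix finitely many cycles of $X$ which span all its cycles over $\D(H)$. Their lifts span the cycles of $\hat X$, and all but $O(1)$ of them lie in $X_m$.

Add the extra edges of $X_m^\sharp$ to $\hat X$. Mark $S_m$ and the edges of $\hat X$ missing from $X_m$. The cells of $X_m^\sharp$ can then be completed to a basis by $O(1)$ cycles of bounded length, supported on marked edges. By Lemmas \ref{h}(1) and \ref{Z},
$$(m+O(1))\,h(X,S)\leq h(X_m,S_m)+O(1).$$

\smallskip
\emph{The family $\cC_m$.} Work with chains on $X_\infty$ over the skew field $\D(\ker\theta)$. They form a finitely generated free module over the Noetherian ring $\D(\ker\theta)[t^{\pm1}]$. Let $W$ be the span of all cycles, $W_m$ that of the cycles of $X_m$, and $W_+=\bigcup_mW_m$. Let $N_I$ be the span of the lifts $t^j\cC$ with $j\in I$.

On chains supported on lifts of $E$, the modules $W$ and $N_\Z$ agree after localization. Their quotient there is a finitely generated torsion module, so it has finite dimension. Moreover $N_{[c,\infty)}$ has finite codimension in $N_\Z\cap W_+$, and there are only finitely many new sources. Hence there is $m_0$ such that every element of $W_+$ supported on the sources lies in $W_{m_0}+N_{[c,\infty)}$.

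Let $\nu\in W_m$ be supported on the sources, and write
$$\nu=\nu_0+\nu_1+\nu_2,\qquad\nu_0\in W_{m_0},\quad\nu_1\in N_{[c,m-c]},\quad\nu_2\in N_{(m-c,\infty)}.$$
Then $\nu_2$ lies in $W_m$ and is supported on levels at least $m-2c$.

Translate the space of all such elements of $W_m$ by $t^{-m}$. Since $tX_m\subset X_{m+1}$, the translates form an increasing sequence in a fixed finite-dimensional space. The sequence stabilizes, say at $m_1$, so $\nu_2\in t^{m-m_1}W_{m_1}$.

We can therefore take for $\cC_m$ the lifts $t^j\cC$ with $c\leq j\leq m-c$, a fixed spanning family for $W_{m_0}$, and the translate of a fixed spanning family for $W_{m_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume that both knots are nontrivial. The hypothesis on $J$ is used only through the following property.
\begin{quote}
$(*)$\quad For some $n$, every finitely generated $L\subset G_J^{(n)}$ has $L^{(\omega)}=1$.
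\end{quote}
If $J$ is pure, this follows from Proposition \ref{tail}. In the other case it holds with $n=1$.

Let $\rho\colon G_K\to G_J$ be the epimorphism. Put $v_K=\vol(K)/6\pi$ and $v_J=\vol(J)/6\pi$, and fix $\varepsilon>0$. Call a state \emph{good} if, for some $d>0$,
$$|S|+\|\cC\|<\varepsilon d,\qquad Z(X,S)<d(v_K+\varepsilon),\qquad h(X,S)>d(v_J-\varepsilon).$$
Goodness is preserved by refinements, by the finite covers described above, and by passing to $X_m$ for large $m$.

\smallskip
\emph{A first good state.} Let $Q$ be the complement of a minimal genus Seifert surface of $K$, and let $R$ be a rose. Proposition \ref{res}, applied to the trivial homomorphism, gives an acyclic model $(P,R)$.

Add a loop $\mu$. For each edge $s$ of $R$, add an elementary block which owns $s$ and equates it to the $\mu$-conjugate of its copy in $R_+$. The result is a system homotopy equivalent to the exterior, whose only source is $\mu$. With the right sign, the abelianization is positive on its directed cycles. It factors through $G_J$.

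Take the $d$-fold cyclic cover, and collapse $d-1$ of the lifts of $\mu$. Let $S$ consist of the remaining lift, and let $\cC=\emptyset$. This is a state, because $\rho(\mu)$ has infinite order. Theorem \ref{LS} gives $Z=dv_K$ and $h=dv_J$, so the state is good for large $d$. Proposition \ref{seg} then gives an acyclic good state.

\smallskip
\emph{Making the blocks silent.} Consider an acyclic good state and any epimorphism $\theta\colon H\to\Z$. We can refine the blocks with respect to $\theta\rho$, and then apply Proposition \ref{seg}. The result is an acyclic good state with image in $\ker\theta$.

If $H\subset L^{(k)}$ for some subgroup $L$, finitely many such operations bring the image into $L^{(k+1)}$. Indeed, $H$ has finitely generated free abelian image in $L^{(k)}/L^{(k+1)}$. So we can first bring the image into $G_J^{(n)}$. Call the resulting image $L$. By $(*)$, $L^{(\omega)}=1$.

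Consider the non-silent blocks of largest weight, and choose $k$ such that none of them has image in $L^{(k)}$. Once the whole image has been brought into $L^{(k)}$, no lift of these blocks can remain unrefined. Thus the largest weight of a non-silent block has dropped. Repeating this, we make all blocks silent.

\smallskip
\emph{Making the image free.} Let $F\rtimes\Z$ be a finite index subgroup of $G_J$, with $F$ free. Pass to the cover defined by $H\cap(F\rtimes\Z)$. If the image is not contained in $F$, apply Proposition \ref{seg} once more. Its hypotheses hold, because the system is acyclic and its blocks are silent.

We now have an acyclic good state with silent blocks and free image. As in Section \ref{secfree}, the sources form a connected graph which contains all vertices and carries the whole image. Lemma \ref{h}(2) gives $h(X,E)\leq\|\cC\|$. By Proposition \ref{free},
$$d(v_K+\varepsilon)>Z(X,S)\geq h(X,S)-\|\cC\|-3|S|>d(v_J-4\varepsilon).$$
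Since $\varepsilon$ is arbitrary, $v_K\geq v_J$.\qed

\section{Proof of Propositions \ref{res} and \ref{tail}}\label{sectech}

\subsection{Proof of Proposition \ref{res}}

We use induction on $d(Q)$. For a product, take $P=R$.

If $Q$ is cut along product annuli, then $Q$ deformation retracts onto the union of $R_-$ and the pieces. So a model of $Q$ is obtained by attaching models of the pieces to $R$, and there are no arrows between different pieces. By Proposition \ref{juh}(2), we may assume that $Q$ is reduced and is not a product.

If $\rho$ is trivial, take a single block. In case (a) of Proposition \ref{juh}(3), apply the induction hypothesis to both pieces and attach the upper model to the lower one. This creates no new directed cycle.

In case (b), let $H=\rho(\pi_1Q)\neq1$ and $\theta=\theta_H\rho$. Decompose $Q$ along a surface $\Sigma$ dual to $\pm\theta$. We obtain $Q'$, with copies $\Sigma_\pm\subset R_\pm(Q')$ of $\Sigma$. The infinite cyclic cover of $Q$ is a union of copies $Q'_j$, where $\Sigma_+\subset Q'_j$ is glued to $\Sigma_-\subset Q'_{j+1}$. Choose the sign so that an element $g$ shifts $j$ by $\theta(g)$.

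The set $\alpha=\Sigma\cap R_-$ consists of arcs, and meets every component of $\Sigma$. So, up to homotopy, $\Sigma$ is obtained from $\alpha$ by attaching edges $s_1,\dots,s_q$. We rebuild $Q$ in three stages.
\begin{enumerate}
\item Attach $\Sigma_-$ to $R_-$ along $\alpha$. This adds the edges $s_i$ to $R$.
\item Attach the components of $Q'$ along $R_-(Q')$, which is the union of $\Sigma_-$ with $R_-$ cut along $\alpha$. Use the models given by the induction hypothesis.
\item Attach $\Sigma\times I$ along $\Sigma\times\partial I\cup\alpha\times I$. For each $i$, this adds one cell, which equates $s_i$ to a path made of its copy in $\Sigma_+$ and two paths in $R$. Let this cell be an elementary block owning $s_i$.
\end{enumerate}

All blocks are silent and have weight less than $d(Q)$. Consider the arrows between blocks in the cyclic cover. Those ending at a block of stage (3) raise $j$ by one, and the others preserve $j$. So a directed cycle through such a block has $\theta>0$, and its holonomy in $H$ is positive. Any other directed cycle lies in the model of one component of $Q'$, where the induction hypothesis applies.\qed

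\subsection{Proof of Proposition \ref{tail}}

\begin{lem}\label{derived}
Let $Q$ be pure, let $\pi=\pi_1Q$, and let $A$ be the group of one of the pieces in Proposition \ref{juh}. Then $A\cap\pi^{(\omega)}\subset A^{(\omega)}$. The same holds when $\pi$ is the group of a pure knot and $A$ is that of the complement of a minimal genus Seifert surface.
\end{lem}

\begin{proof}
It suffices to show that, for all large $n$, the first rational homology of the preimage of the piece injects in that of the $\pi^{(n)}$-cover. Indeed, this says that $A\cap\pi^{(n+1)}=(A\cap\pi^{(n)})^{(1)}$.

Let $\Lambda$ be poly-(torsion-free abelian). By Strebel's theorem \cite{Str}, a map of free $\Q\Lambda$-modules is injective if it is injective after augmentation. Hence $H_2(Q_0,R_\pm;\Q\Lambda)=0$ for every pure $Q_0$ and every homomorphism $\pi_1Q_0\to\Lambda$. By excision, this settles the case of a horizontal surface.

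In case (b), work in the infinite cyclic cover. It is built from $Q'_0$ by attaching copies of $Q'$ along $\Sigma_-$ or $\Sigma_+$. The surface $\Sigma_\pm$ meets the rest of $R_\pm(Q')$ along arcs, so $H_2(R_\pm(Q'),\Sigma_\pm;\Q\Lambda)=0$. Hence $H_2(Q',\Sigma_\pm;\Q\Lambda)=0$, which gives the injectivity. The Seifert surface is treated in the same way.

For product annuli, let $Q_0$ be the piece. It remains to see that $H_2(R_-,R_-(Q_0))$ vanishes in the cover. Each component of $R_-\smallsetminus R_-(Q_0)$ contains an essential curve. Since $H_2(Q,R_-;\Q\Lambda)=0$, we have $\pi_1R_-\cap\pi^{(n)}=(\pi_1R_-)^{(n)}$. The group $\pi_1R_-$ is free, so these curves have infinite order in $\pi/\pi^{(n)}$ for large $n$. The lifts of these components are then noncompact, and the relative $H_2$ vanishes.
\end{proof}

Let $G=G_J$, and order $G/G^{(\omega)}$ using the rational derived series. Apply Proposition \ref{res} to the Seifert surface complement and its homomorphism to this group. Complete the model to a system for the exterior of $J$, as in Section \ref{secmain}.

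A non-elementary block would come from a piece, obtained by repeated cuts, whose group $A$ lies in $G^{(\omega)}$. Repeated use of Lemma \ref{derived} gives $A=A^{(\omega)}$. This is impossible, since $b_1(A)=b_1(R_-)>0$. So all blocks are elementary.

The construction uses finitely many classes $\theta_H$. For large $n$, each of them factors through the image of the corresponding piece in $G/G^{(n)}$. So no directed cycle has trivial holonomy in $G/G^{(n)}$, and the dependency graph of the $G^{(n)}$-cover has no directed cycle. Every finite subcomplex of this cover therefore collapses to a graph, by removing the last blocks first.

Thus $G^{(n)}$ is a direct limit of free groups. A finitely generated subgroup of it is finitely presented, by Scott's theorem. So it lifts to one of these groups, and is free.\qed

\section{Open questions}\label{open}

(1) Can the hypothesis on $K$ be removed? For a general knot, a taut piece need not be a rational homology product. The cocycle used to open a source may then fail to extend across that piece, and our argument stops there.

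\smallskip
(2) If $K$ is pure and $G_K$ maps onto $G_J$, does $G_J$ always satisfy $(*)$? A positive answer would remove the hypothesis on $J$ from Theorem \ref{main}.

\smallskip
(3) Is $\vol(K)\geq2\vol(J)$ when the longitude is killed? Equality holds when $K$ is the connected sum of $J$ with its reversed mirror image.

\begin{thebibliography}{AFW}

\bibitem[Ag]{Ag} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem[AL]{AL} I.~Agol and Y.~Liu, \emph{Presentation length and Simon's conjecture}, J. Amer. Math. Soc. 25 (2012).

\bibitem[AR]{AR} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

\bibitem[AFW]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, EMS, 2015.

\bibitem[BA]{BA} F.~Ben Aribi, \emph{The $L^2$-Alexander invariant detects the unknot}, Ann. Sc. Norm. Super. Pisa 15 (2016).

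\bibitem[DM]{DM} N.~Dershowitz and Z.~Manna, \emph{Proving termination with multiset orderings}, Comm. ACM 22 (1979).

\bibitem[FJR]{FJR} S.~Friedl, A.~Juh\'asz and J.~Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. 4 (2011).

\bibitem[FL]{FL} S.~Friedl and W.~L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem[Ho]{How} J.~Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981).

\bibitem[JL]{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem[Ju1]{J1} A.~Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).

\bibitem[Ju2]{J2} A.~Juh\'asz, \emph{The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. 14 (2010).

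\bibitem[LZ]{LZ} W.~Li and W.~Zhang, \emph{An $L^2$-Alexander invariant for knots}, Commun. Contemp. Math. 8 (2006).

\bibitem[L\"u]{Luc} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Ly]{Ly} R.~Lyons, \emph{Identities and inequalities for tree entropy}, Combin. Probab. Comput. 19 (2010).

\bibitem[MO]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of the G\"okova Geometry-Topology Conference 2007.

\bibitem[Ni]{Ni} Y.~Ni, \emph{Sutured Heegaard diagrams for knots}, Algebr. Geom. Topol. 6 (2006).

\bibitem[SP]{SP} P.~S\'anchez-Peralta, \emph{Simon's knot genus problem and Lewin 3-manifold groups}, arXiv:2603.26580.

\bibitem[Sc]{Sch} A.~Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem[SW]{SW} D.~Silver and W.~Whitten, \emph{Knot group epimorphisms}, J. Knot Theory Ramifications 15 (2006).

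\bibitem[St]{Str} R.~Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. 49 (1974).

\end{thebibliography}

\end{document}
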